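\documentclass{amsart}

\usepackage{amsfonts}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{problem}[thm]{Problem}

\newcommand\CS{\operatorname{CS}}
\newcommand\area{\operatorname{area}}
\newcommand\col{\operatorname{col}}
\newcommand\row{\operatorname{row}}
\newcommand\Li{\operatorname{Li}_2}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}
\newcommand\ee{\mathbf{e}}
\newcommand\tq{\tilde q}
\newcommand\tG{\widetilde G}
\newcommand\tK{\widetilde K}
\newcommand\CC{\mathbb{C}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\ZZ{\mathbb{Z}}

\title[Differential transcendence of $q$-Bessel ratios]{Differential transcendence of ratios of Hahn--Exton $q$-Bessel functions and of partial theta series}
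\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The number of connected skew shapes of area $n$ is the coefficient of $q^n$ in a ratio of Hahn--Exton $q$-Bessel functions. Our first main result is that this series satisfies no algebraic differential equation in $q$. The proof uses a modular relation for the $q$-Lommel recurrence, which produces poles that no such equation allows. Our second main result is the differential transcendence of a family of partial theta series, proved by a $p$-adic argument. The family contains $\sum q^{n^3}$, which answers a question going back to Lipshitz and Rubel. It follows that the area generating function for stack polyominoes and Ramanujan's third order mock theta function $f(q)$ are also differentially transcendental.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the nature of certain $q$-series as functions of the base $q$. We write $(a;q)_n=\prod_{i=0}^{n-1}(1-aq^i)$ for $0\le n\le\infty$, and
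\[
{}_1\phi_1(0;c;q,z)=\sum_{j\ge0}\frac{(-1)^jq^{\binom j2}z^j}{(q;q)_j(c;q)_j}.
\]
Up to normalization this series is the \emph{Hahn--Exton $q$-Bessel function} $J_\nu$, with $c=q^{\nu+1}$.

Let $\CS$ be the set of nonempty connected skew shapes, or parallelogram polyominoes, up to translation. Let $\col(\alpha)$, $\row(\alpha)$ and $\area(\alpha)$ be the numbers of columns, rows and cells of $\alpha\in\CS$. The enumeration of these shapes by area goes back to Klarner and Rivest \cite{KR}. The following refinement is due to Delest and F\'edou for $y=1$ and to Bousquet-M\'elou and Viennot in general.

\begin{thm}[\cite{DF,BMV}]\label{thm:DF}
The series $P(x,y)=\sum_{\alpha\in\CS}x^{\col(\alpha)}y^{\row(\alpha)}q^{\area(\alpha)}$ satisfies
\[
P(x,y)=\frac{qxy}{1-qy}\cdot\frac{{}_1\phi_1(0;q^2y;q,q^2x)}{{}_1\phi_1(0;qy;q,qx)}
=\frac{qxy}{1-q(x+y)-P(qx,qy)}.
\]
\end{thm}

In the notation of Kim and Stanton \cite{KS},
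\[
P(q^\nu z^2,q^\nu)=-q^\nu z\,\frac{J_{\nu+1}(z;q^{-1})}{J_\nu(z;q^{-1})}.
\]
They studied this ratio as a series in $z$ and related it to $q$-Lommel polynomials; see also \cite{KS2}. Their $q$-analog of Kishore's theorem comes from a $q$-difference equation in $z$, which replaces the Riccati equation for the classical ratio $J_{\nu+1}/J_\nu$. When shapes are counted by area alone we must put $z=1$, and that equation is lost. One may then ask whether
\[
P(1,1)=q+2q^2+4q^3+9q^4+20q^5+\cdots
\]
satisfies any differential equation, linear or not.

\begin{defn}
A formal Laurent series or meromorphic function $y(x)$ is \emph{differentially algebraic} if $Q(x,y,y',\dots,y^{(r)})=0$ for some nonzero polynomial $Q$ over $\CC$. Otherwise it is \emph{differentially transcendental}.
\end{defn}

Linear equations can be excluded by finding infinitely many singularities. For nonlinear equations even a natural boundary is not an obstruction. The series $1/(q;q)_\infty$, which counts ordinary shapes by area, is differentially algebraic because it is essentially a modular form. So is the Rogers--Ramanujan continued fraction, which closely resembles the continued fraction in Theorem~\ref{thm:DF}. Our first main result is that skew shapes behave differently.

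\begin{thm}\label{thm:main1}
The series $\sum_{\alpha\in\CS}q^{\area(\alpha)}$ is differentially transcendental. More generally, for every integer $\nu\ge0$ the ratio $J_{\nu+1}(1;q^{-1})/J_\nu(1;q^{-1})$ is a differentially transcendental series in $q$.
\end{thm}

Difference Galois theory gives strong results on differential transcendence with respect to the variable of a $q$-difference equation \cite{ADH}. It also treats derivatives in $q$ while that variable remains free \cite{DVH}. Such results do not survive specialization of the variable, as the Rogers--Ramanujan case shows. We know of no earlier proof that applies to $P(1,1)$.

\medskip

The same difficulty occurs for much simpler series. Jacobi found a differential equation for $\sum q^{n^2}$. Whether $\sum q^{n^3}$ has one is a question that goes back to the work of Lipshitz and Rubel on gap series \cite{LR}; see also Pak's survey \cite{Pak}. As far as we know it has remained open. Our second main result answers it.

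\begin{thm}\label{thm:main2}
Let $d\ge2$ and let $\chi:\ZZ\to\QQ$ be periodic and not identically zero. Suppose that $d$ is odd or that $\chi$ is not an even function. Then $\sum_{n\ge1}\chi(n)q^{n^d}$ is differentially transcendental.
\end{thm}

For $d=2$ the hypothesis cannot be weakened, since an even $\chi$ gives a theta function. We do not settle the case of even $d\ge4$ and even $\chi$.

\begin{cor}\label{cor:main}
The following series are differentially transcendental:
\begin{enumerate}
\item $\sum_{n\ge0}q^{n^d}$ for every odd $d\ge3$;
\item the area generating function for stack polyominoes, or unimodal compositions;
\item Ramanujan's mock theta function $f(q)=\sum_{n\ge0}q^{n^2}/(-q;q)_n^2$.
\end{enumerate}
\end{cor}

Both proofs begin in the same way. A differential equation for a $q$-series passes to its asymptotic expansion at $q=1$, and a minimal equation for that expansion is not identically singular along it. We then transport the minimal equation to a place where Cauchy's existence theorem gives a contradiction. The transport is complex analytic for Theorem~\ref{thm:main1} and $p$-adic for Theorem~\ref{thm:main2}.

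The first proof borrows a tool from quantum topology. The denominator of $P(1,1)$ is the $q$-series of the figure-eight knot \cite{GZ}. Proposition~\ref{prop:Z} below is a form of the Andersen--Kashaev integral for this knot \cite{AK}, whose factorization into $q$-series was found by Garoufalidis and Kashaev \cite{GK} and extended in \cite{GGM}. We include a proof of the version we need. The second proof uses the $p$-adic gluing of expansions at roots of unity that underlies Habiro's ring \cite{Habiro}.

Section~\ref{sec:ade} contains three lemmas on differential equations and analytic functions. In Section~\ref{sec:rec} we construct and estimate solutions of the $q$-Lommel recurrence. In Section~\ref{sec:asy} we find the asymptotic expansion of the $q$-Bessel ratio, with an exponentially small error. Theorems~\ref{thm:main1} and \ref{thm:main2} are proved in Sections~\ref{sec:proof} and \ref{sec:theta}, and Section~\ref{sec:open} lists open problems.

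\section{Algebraic differential equations}\label{sec:ade}

We use freely that differentially algebraic functions form a field closed under differentiation and composition \cite{Rubel}. For a polynomial $S(x,y_0,\dots,y_{r-1})$ we write $S[y]=S(x,y,y',\dots,y^{(r-1)})$.

\begin{lem}\label{lem:normal}
Let $\Bbbk$ be $\QQ$ or $\CC$, and let $\hat y$ be a differentially algebraic power series over $\Bbbk$ in $x-1$ or in $1/x$. Then there are $r\ge1$ and $S,T\in\Bbbk[x,y_0,\dots,y_{r-1}]$ such that
\[
S[\hat y]\,\hat y^{(r)}=T[\hat y],\qquad S[\hat y]\ne0.
\]
\end{lem}

\begin{proof}
The coefficients of an equation $Q[\hat y]=0$ solve a linear system over $\Bbbk$, so we may take $Q$ over $\Bbbk$. Choose $Q$ of least order $r-1$, and then of least degree in $y_{r-1}$. By minimality $S=\partial Q/\partial y_{r-1}$ satisfies $S[\hat y]\ne0$. Now differentiate $Q[\hat y]=0$.
\end{proof}

For $\hat y\in\CC[[1/\sigma]]$ we write $y\sim\hat y$ on a set if $\hat y$ is an asymptotic expansion of $y$, uniformly as $\sigma\to\infty$ in that set. The next lemma says that a solution cannot have poles hidden in very small discs.

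\begin{lem}\label{lem:nopole}
Let $y(\sigma)$ be a meromorphic solution of $S[y]y^{(r)}=T[y]$ in the upper half-plane, and let $\hat y\in\CC[[1/\sigma]]$ satisfy $S[\hat y]\ne0$. Let $\sigma_m=\sigma_*+m$ for $m\ge1$, where $\Im\sigma_*>0$. Suppose that, for every $b>0$, we have $y\sim\hat y$ on the union of the annuli
\begin{equation}\label{eq:annuli}
\tfrac12m^{-b}\le|\sigma-\sigma_m|\le2m^{-b}.
\end{equation}
Then for some $b>0$ and all large $m$, the function $y$ is holomorphic in the disc $|\sigma-\sigma_m|\le m^{-b}$.
\end{lem}

\begin{proof}
Put $\sigma'=\sigma_m+m^{-b}$ and $\mathbf p=(\sigma',y(\sigma'),\dots,y^{(r-1)}(\sigma'))$. By Cauchy's estimates, $y^{(j)}\sim\hat y^{(j)}$ at the points $\sigma'$. Hence there is an $a\ge1$, independent of $b$, with the following properties for large $m$. We have $|S(\mathbf p)|\ge2m^{-a}$, and on the unit polydisc about $\mathbf p$ the polynomials $S$, $T$ and their first partial derivatives are bounded by $m^a/(r+1)$.

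On the polydisc of radius $m^{-2a}$ about $\mathbf p$ we then have $|S|\ge m^{-a}$ and $|T/S|\le m^{2a}$. By Cauchy's existence and uniqueness theorem for $y^{(r)}=T/S$, the function $y$ is holomorphic for $|\sigma-\sigma'|<m^{-4a}$. Take $b=4a+1$.
\end{proof}

We also need the following theorem of Carlson \cite[\S5.8]{Titchmarsh}.

\begin{lem}\label{lem:carlson}
Let $E(\sigma)$ be holomorphic and $O(e^{C|\sigma|})$ in a closed half-plane. If $E(\sigma)=O(e^{-c|\sigma|})$ on the boundary line for some $c>0$, then $E=0$.
\end{lem}

\section{Solutions of the $q$-Lommel recurrence}\label{sec:rec}

At $z=1$ and $\nu=0$ the recurrence for the $q$-Lommel polynomials of Koelink and Swarttouw \cite{KoS} is
\begin{equation}\label{eq:rec}
X_{n+1}+X_{n-1}=(2-q^n)X_n.
\end{equation}
In this section we construct a solution that is exponentially small as $q\to1$ along one side of a circle tangent to the unit circle.

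\begin{defn}
For $|q|<1$ let
\[
A_n(x;q)=\sum_{j\ge0}\frac{(-1)^jq^{j(j+1)/2+nj}x^j}{(qx;q)_j^2},
\]
and define $G_n(q)$ and $K_n(q)$ by
\[
U_n(\xi;q)=e^{(n+1/2)\xi}\,\frac{(qe^\xi;q)_\infty^2}{(q;q)_\infty^2}\,A_n(e^\xi;q)=G_n(q)+K_n(q)\xi+O(\xi^2).
\]
\end{defn}

Shifting the summation index gives
\[
xA_{n+1}-(2-q^n)A_n+x^{-1}A_{n-1}=x^{-1}(1-x)^2.
\]
The right side is $O(\xi^2)$ for $x=e^\xi$, so $G_n$ and $K_n$ both satisfy \eqref{eq:rec}. Their Wronskian is therefore independent of $n$. As $n\to\infty$ we have $G_n=1+O(q^n)$ and $K_n=n+\text{const}+O(nq^n)$, so
\begin{equation}\label{eq:wr}
G_0K_1-G_1K_0=1.
\end{equation}
Also $G_0(0)=1$ and $K_0(0)=1/2$. For $x=y=1$ the denominator ${}_1\phi_1(0;q;q,q)$ in Theorem~\ref{thm:DF} is $G_0$, and the rest of that expression is $G_1-G_0$. Thus
\begin{equation}\label{eq:P}
P(1,1)=G_1/G_0-1.
\end{equation}
There are $2^{n-1}$ ribbons of area $n$, so $P(1,1)$ has a pole $q_*$ with $0<|q_*|\le1/2$. Hence $G_0(q_*)=0$.

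Let $\ee(z)=e^{2\pi iz}$. In this and the next two sections $\sigma$ lies in the upper half-plane, and
\[
\tau=-1/\sigma,\qquad q=\ee(\tau),\qquad \tq=\ee(\sigma),\qquad N=|\sigma|.
\]
The symbols $G_n$ and $K_n$ mean $G_n(q)$ and $K_n(q)$, while $\tG=G_0(\tq)$ and $\tK=K_0(\tq)$. Fix $\sigma_*$ with $\ee(\sigma_*)=q_*$. Fix $R$ and $R_0$ such that $0<R<\Im\sigma_*<R_0-1$ and $\tG\tK\ne0$ for $\Im\sigma\ge R_0-1$. Let $\mathcal S$ be the strip $R\le\Im\sigma\le R_0+1$. Finally put
\[
v=\frac1\pi\Im\Li(e^{\pi i/3})=0.323\ldots,
\]
where $\Li$ is the dilogarithm. On the unit circle $\Im\Li(e^{i\theta})$ has derivative $-\log|2\sin(\theta/2)|$. So the maximum principle gives $|\Im\Li(x)|\le\pi v$ for $|x|\le1$.

\begin{lem}\label{lem:upper}
As $\sigma\to\infty$ with $\Im\sigma\ge R$, the numbers $|K_0|$, $|K_1|$ and $\sup_{n\ge0}|G_n|$ are at most
\[
\exp\left(v|\Re\sigma|+2\Im\sigma+O(\log^2N)\right).
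\]
\end{lem}

\begin{proof}
We have $|\tau|=1/N$ and $\Im\tau\ge R/N^2$. Hence for $t\ge1$ the point $t\tau$ is at distance at least $c/N$ from $\ZZ$, for some constant $c>0$. It follows that $\log(1-\ee(t\tau))$ has total variation $O(\log N)$ on each interval of length $N$ in $t\ge1$. Comparing a sum with an integral, we obtain
\begin{align*}
-2\log|(q;q)_j|&=-2\Re\int_0^j\log(1-\ee(t\tau))\,dt+O((1+j/N)\log N)\\
&=\Re\frac{i\sigma\,(\Li(q^j)-\Li(1))}{\pi}+O((1+j/N)\log N).
\end{align*}
The main term is at most $v|\Re\sigma|+2\Im\sigma$. Moreover $|q|^{j(j+1)/2+nj}\le e^{-\pi Rj^2/N^2}$, and
\[
\sum_{j\ge0}\exp\left(C(1+j/N)\log N-\pi Rj^2/N^2\right)=\exp(O(\log^2N)).
\]
This proves the bound for $G_n$. The $j$th term of $K_n$ is that of $G_n$ multiplied by
\[
n+\frac12+j-2\sum_{l>j}\frac{q^l}{1-q^l},
\]
which is $O(j+N^4)$ for $n=0,1$. The same bound follows.
\end{proof}

\begin{defn}
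Define two more solutions of \eqref{eq:rec} by
\[
Z_n=\tG K_n+\sigma\tK G_n,\qquad Z_n^*=\tG K_n-\sigma\tK G_n.
\]
\end{defn}

Since $G_n$ and $K_n$ have real Taylor coefficients, $Z_n^*(\sigma)=\overline{Z_n(-\bar\sigma)}$.

\begin{prop}\label{prop:Z}
Let $n\in\{0,1\}$ and $\sigma\in\mathcal S$. Then $Z_n=O(Ne^{-vN})$ as $\Re\sigma\to-\infty$. Equivalently, $Z_n^*=O(Ne^{-vN})$ as $\Re\sigma\to+\infty$.
\end{prop}

\begin{proof}
As $\Re\sigma\to-\infty$ we can write $\tau=\omega^2/N$, where $\omega=e^{i\delta}$ and $0<\delta=O(1/N)$. For $z\in\CC$ put $x=\ee(z)$, $\tilde x=\ee(z/\tau)$ and $u=z+(1+\tau)/2$. Let
\[
\varphi(z)=\frac{(qx;q)_\infty}{(\tilde x;\tq)_\infty},\qquad
F_n(z)=\varphi(z)^2\,\ee\!\left(\frac{z(z+1+\tau)}{2\tau}+nz\right).
\]
The function $\varphi$ is Faddeev's quantum dilogarithm \cite{Faddeev}; in the notation of \cite[Appendix~A]{AK} it is $\Phi_b(iu/b)$ with $b^2=\tau$. Its poles are the points $k+j\tau$ with integers $j,k\ge0$. We use two of its standard properties. The first is that
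\begin{equation}\label{eq:inv}
\varphi(z)\varphi(-1-\tau-z)\,\ee(u^2/2\tau)\quad\text{is independent of $z$.}
\end{equation}
The second is that, for $|\Re(\bar\omega u)|<\Re(\bar\omega(1+\tau))/2$ and $0<\kappa\le1/2$,
\begin{equation}\label{eq:int}
\log\varphi(z)=\int_{\bar\omega(\mathbb R+i\kappa)}\frac{e^{2us}\,ds}{4s\sinh s\,\sinh\tau s}.
\end{equation}
Let $I_n$ be the integral of $F_n(z)\,dz$ along the line $u=\frac13+i\omega y$, $y\in\mathbb R$. We first estimate $I_n$ and then evaluate it.

\emph{Step 1: $I_n=O(e^{-vN})$.} If $\sinh\tau s$ is replaced by $\tau s$ in \eqref{eq:int}, the residues at $s=\pi i,2\pi i,\dots$ sum to $\Li(-\ee(u))/(2\pi i\tau)$ for $y>0$. For $y\le0$ we get the analytic continuation of this function along the line. Take $\kappa=1/(2+|y|)$. On the contour we have
\[
\frac1{\sinh\tau s}-\frac1{\tau s}=O(|\tau s|),\qquad e^{2us}=O(e^{2|s|/3}),
\]
so the replacement changes the integral by $O((1+|y|)/N)$. Therefore
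\[
\log|F_n|=\Re\frac{W(u)}{\tau}+O(1+|y|),\qquad W(u)=\frac{\Li(-\ee(u))}{\pi i}+\pi iu^2.
\]
We have $\Re W(1/3)=-v$, so $\Re(W(1/3)/\tau)=-vN+O(1)$. Further,
\[
W'(u)=\pm2\pi iu-2\log(1+\ee(\pm u))\qquad\text{for }\pm y\ge0,
\]
with the principal logarithm. Since $\delta=O(1/N)$, it follows that, uniformly in $y$,
\[
\frac{d}{dy}\Re\frac{W(u)}{\tau}=N\Re(i\bar\omega W'(u))=\mp2N\psi(|y|)+O(1),
\]
where $\psi(y)=\frac\pi3-\arg(1+e^{2\pi i/3-2\pi y})$. This function increases from $0$ to $\pi/3$ on $y\ge0$. Hence
\[
\log|F_n|\le-vN-2N\int_0^{|y|}\psi(t)\,dt+O(1+|y|),
\]
and integration over $y$ proves the claim.

\emph{Step 2: evaluation of $I_n$.} From the product formula for $\varphi$, for $j,k\ge0$,
\begin{equation}\label{eq:shift}
F_n(z+k+j\tau)=F_n(z)\cdot\frac{(-1)^jq^{j(j+1)/2+nj}x^j}{(qx;q)_j^2}\cdot\frac{(-1)^k\tq^{\,k(k+1)/2}\tilde x^{-k}}{(\tq/\tilde x;\tq)_k^2}.
\end{equation}
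Fix $\tau$ and write $u=\omega(\alpha+i\beta)$. All the poles lie in the half-plane $\alpha>\frac13\cos\delta$ to the right of the line of integration. We check that the contour can be closed in this half-plane.

Where $\Im z\ge1$ and $\Im(z/\tau)\ge1$, the function $\varphi$ is bounded. Where $\Im z\le-1$ and $\Im(z/\tau)\le-1$, the function $\varphi(z)\ee(u^2/2\tau)$ is bounded, by \eqref{eq:inv}. In both regions $F_n=O(e^{-2\pi(N\alpha-1)|\beta|})$, and $|\beta|/|u|$ is bounded below for large $|u|$. The rest of the half-plane lies within a bounded distance of the cone spanned by $1$ and $\tau$. There \eqref{eq:shift} shows that $F_n$ has Gaussian decay outside small discs about the points of $\ZZ+\tau\ZZ$.

Thus $I_n$ is $\pm2\pi i$ times the sum of the residues. By \eqref{eq:shift} this sum is the residue at $z=0$ of $F_n(z)A_n(x;q)A_0(1/\tilde x;\tq)$. Put $\xi=2\pi iz$, so that $1/\tilde x=e^{\sigma\xi}$. Up to factors $1+O(\xi^2)$ we have
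\[
\frac{\tilde x}{(1-\tilde x)^2}=\frac1{\sigma^2\xi^2},\qquad(\tq\tilde x;\tq)_\infty(\tq/\tilde x;\tq)_\infty=(\tq;\tq)_\infty^2.
\]
Hence the function in question is
\[
\frac{(q;q)_\infty^2}{(\tq;\tq)_\infty^2}\cdot\frac{U_n(\xi;q)\,U_0(\sigma\xi;\tq)}{\sigma^2\xi^2}\,(1+O(\xi^2)),
\]
and
\[
I_n=\pm\frac{(q;q)_\infty^2}{\sigma^2(\tq;\tq)_\infty^2}\,Z_n.
\]
By the transformation formula for Dedekind's eta function, $|(q;q)_\infty/(\tq;\tq)_\infty|^2$ lies between two positive constant multiples of $N$. The proposition now follows from Step~1.
\end{proof}

\section{An asymptotic expansion for the ratio}\label{sec:asy}

Let $h=2\pi i\tau=-2\pi i/\sigma$, so that $q=e^h$. We seek approximate solutions of \eqref{eq:rec} with $X_{n+1}/X_n=\rho(nh)$. Let $\rho_0(s)$ be the solution of
\[
\rho_0+1/\rho_0=2-e^s,\qquad\rho_0(0)=e^{-\pi i/3},
\]
that is holomorphic near $s=0$. Then $(\log\rho_0)'(0)=-i/\sqrt3$. The next lemma uses the standard iteration on shrinking discs, as in \cite{Neishtadt}.

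\begin{lem}\label{lem:rho}
There are constants $s_0,\eta,C>0$ and functions $\rho_k(s,h)$, $k\ge1$, holomorphic for $|s|\le s_0$ and $|h|\le\eta/(k+1)$, with the following properties. Put
\[
\epsilon_k(s,h)=\rho_k(s,h)+\frac1{\rho_k(s-h,h)}-2+e^s.
\]
Then $|\rho_k-\rho_0|\le C|h|$ and $|\epsilon_k|\le C2^{-k}$, and $\rho_{k+1}-\rho_k$ is divisible by $h^{k+1}$.
\end{lem}

\begin{proof}
Choose $s_0$ so that $\rho_0$, $1/\rho_0$ and $1/(1-\rho_0^{-2})$ are holomorphic for $|s|\le3s_0$. Starting from $\rho_0$, define
\[
\rho_{k+1}=\rho_k+\delta_k,\qquad\delta_k=-\epsilon_k/(1-\rho_0^{-2}).
\]
Suppressing the argument $h$, we have
\begin{equation}\label{eq:eps}
\epsilon_{k+1}(s)=\frac{\delta_k(s)}{\rho_0(s)^2}-\frac{\delta_k(s-h)}{\rho_k(s-h)\rho_{k+1}(s-h)}.
\end{equation}
Let $D$ be a large constant and let $\|\cdot\|_k$ be the maximum over $|s|\le2s_0-kD|h|$. We have $\|\epsilon_0\|_0\le C_0|h|$.

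Suppose that $\|\epsilon_j\|_j\le C_0|h|2^{-j}$ for $j\le k$. Then $\rho_k$ and $\rho_{k+1}$ are $\rho_0+O(h)$, uniformly in $k$. By Cauchy's estimate, $|\delta_k(s)-\delta_k(s-h)|\le\|\delta_k\|_k/(D-1)$ on the next disc. Hence \eqref{eq:eps} gives
\[
\|\epsilon_{k+1}\|_{k+1}\le C_1(1/D+|h|)\,\|\epsilon_k\|_k,
\]
where $C_1$ does not depend on $k$ or $D$. Take $D$ large and then $\eta$ small, so that the factor is at most $1/2$ and $D\eta\le s_0$. The estimates follow by induction. Equation \eqref{eq:eps} also shows inductively that $\epsilon_k$ is divisible by $h^{k+1}$.
\end{proof}

Let $y_k(\sigma)=\rho_k(0,-2\pi i/\sigma)$ and $A=4\pi/\eta$. The function $y_k$ is holomorphic for $|\sigma|\ge Ak$, including at infinity, and it is bounded there uniformly in $k$. There is a series $\hat y\in\CC[[1/\sigma]]$ that agrees with each $y_k$ modulo $\sigma^{-k-1}$. We call $k$ \emph{adapted} to $\sigma$ if $4Ak\le N\le16Ak$.

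For $B>0$ let
\[
\Omega_B=\{\sigma\in\mathcal S:\ \Re\sigma>0,\ |\tG\tK|\ge N^{-B}\}.
\]
Since $\tG$ and $\tK$ are bounded on $\mathcal S$, each of $|\tG|$ and $|\tK|$ is at least a constant times $N^{-B}$ on $\Omega_B$.

\begin{prop}\label{prop:asy}
Fix $B>0$. There is a $c>0$ such that, for all large $\sigma\in\Omega_B$ and all $k$ adapted to $\sigma$,
\[
|Z_0|\ge e^{vN-o(N)},\qquad\left|\frac{G_1}{G_0}-y_k\right|\le e^{-cN},\qquad\left|\frac{Z_1}{Z_0}-y_k\right|\le e^{-cN}.
\]
Moreover $G_1/G_0\sim\hat y$ and $Z_1/Z_0\sim\hat y$ on $\Omega_B$.
\end{prop}

\begin{proof}
By \eqref{eq:wr} we have $G_0Z_1^*-G_1Z_0^*=\tG$. Proposition~\ref{prop:Z} therefore gives
\begin{equation}\label{eq:lower}
\max(|G_0|,|G_1|)\ge e^{vN-o(N)}.
\end{equation}

Let $M=\lfloor\eta'N\rfloor$, where $\eta'>0$ is a small constant. Define $Y_0=1$ and $Y_{n+1}=\rho_k(nh,h)Y_n$ for $0\le n\le M$. In this range
\[
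\log|\rho_k(nh,h)|=-\frac{2\pi n}{\sqrt3}\Re\frac1\sigma+O\!\left(\frac{n^2}{N^2}+\frac1N\right)\le-\frac nN+O\!\left(\frac1N\right),
\]
so $Y_n=O(e^{-n^2/3N})$. Put $W_n=G_nY_{n+1}-G_{n+1}Y_n$. By \eqref{eq:rec},
\[
W_n-W_{n-1}=\epsilon_k(nh,h)\,G_nY_n\qquad(1\le n\le M).
\]
Sum over $n$ and use Lemmas~\ref{lem:upper} and \ref{lem:rho}. For some $c'>0$ we obtain
\[
|G_0y_k-G_1|=|W_0|\le\left(e^{-M^2/3N}+M2^{-k}\right)e^{vN+o(N)}\le e^{(v-c')N}.
\]
Since $y_k$ is bounded, \eqref{eq:lower} now gives $|G_0|\ge e^{vN-o(N)}$ and the estimate for $G_1/G_0$. The estimates for $Z_0$ and $Z_1/Z_0$ follow from $Z_n=2\sigma\tK G_n+Z_n^*$ and Proposition~\ref{prop:Z}.

Finally, the Schwarz lemma at infinity gives $|y_{j+1}-y_j|\le C(A(j+1)/N)^{j+1}$ for $j<k$, and here $A(j+1)/N\le1/4$. Summing over $j$ shows that $y_k-y_J=O(N^{-J-1})$ for each fixed $J$. This proves the last assertion.
\end{proof}

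\section{Differential transcendence of the ratio}\label{sec:proof}

We first prove that the asymptotic series is itself differentially transcendental.

\begin{thm}\label{thm:formal}
The formal series $\hat y$ is differentially transcendental.
\end{thm}

\begin{proof}
Suppose not. Take $r,S,T$ from Lemma~\ref{lem:normal} and put $Q[y]=S[y]y^{(r)}-T[y]$. Let $y=Z_1/Z_0$, a meromorphic function in the upper half-plane. We show that $y$ satisfies $Q[y]=0$, and then that its poles contradict Lemma~\ref{lem:nopole}.

\emph{Step 1: $Q[y]$ is exponentially small on a half-line.} There are constants $a$ and $C$ such that $|Q[y_k]|\le C|\sigma|^a$ for $|\sigma|\ge2Ak$ and all $k$. Since $Q[\hat y]=0$, the function $\sigma^{-a}Q[y_k]$ vanishes at infinity to order at least $k$, if $a$ is a sufficiently large integer. By the Schwarz lemma,
\[
|Q[y_k]|\le CN^a2^{-k}\qquad(N\ge4Ak).
\]
Let $\Im\sigma=R_0$ with $\Re\sigma$ large and positive. The unit disc about $\sigma$ lies in $\Omega_1$, and $k=\lfloor N/8A\rfloor$ is adapted to all its points. By Proposition~\ref{prop:asy} and Cauchy's estimates, $y-y_k$ and its first $r$ derivatives are exponentially small at $\sigma$. Hence, for some $c>0$,
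\begin{equation}\label{eq:small}
Q[y]=O(e^{-cN})\qquad(\Im\sigma=R_0,\ \Re\sigma\to+\infty).
\end{equation}

\emph{Step 2: $Q[y]=0$.} For a large integer $D$, the function $E=Z_0^DQ[y]$ is a homogeneous polynomial of degree $D$ in $Z_0$, $Z_1$ and their derivatives, with coefficients in $\CC[\sigma]$. By Lemma~\ref{lem:upper} and Cauchy's estimates, $E$ is holomorphic and $O(e^{C|\sigma|})$ for $\Im\sigma\ge R_0$. On the line $\Im\sigma=R_0$ we have
\[
|E|\le\begin{cases}e^{DvN-cN+o(N)}&\text{as }\Re\sigma\to+\infty,\\ e^{-DvN+o(N)}&\text{as }\Re\sigma\to-\infty.\end{cases}
\]
The first bound follows from \eqref{eq:small} and Lemma~\ref{lem:upper}. The second follows from Proposition~\ref{prop:Z} and Cauchy's estimates. Thus $Ee^{-(Dv-c/2)\sigma}$ decays exponentially at both ends of the line, and $E=0$ by Lemma~\ref{lem:carlson}. So $Q[y]=0$ throughout the upper half-plane.

\emph{Step 3: the poles of $y$.} Let $\sigma_m=\sigma_*+m$. The function $\tG\tK$ is holomorphic, has period $1$, and is not identically zero. So for each $b$ there is a $B$ such that the annuli \eqref{eq:annuli} lie in $\Omega_B$ for large $m$. By Proposition~\ref{prop:asy} and Lemma~\ref{lem:nopole}, there is a $b$ for which $y$ is holomorphic in the disc $\Delta_m=\{|\sigma-\sigma_m|\le m^{-b}\}$ for all large $m$.

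On the boundary of $\Delta_m$ we have $|Z_0|\ge e^{vm-o(m)}$. At the center $\tq=q_*$, so $\tG=0$ and $Z_0=-Z_0^*=O(me^{-vm})$. By the minimum modulus principle, $Z_0$ has a zero in $\Delta_m$. Since $y$ is holomorphic there, $Z_1$ vanishes at the same point. By \eqref{eq:wr} the vectors $(G_0,G_1)$ and $(K_0,K_1)$ are linearly independent, so $\tG=\tK=0$ at this point. This contradicts \eqref{eq:wr} with $q$ replaced by $\tq$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main1}]
Suppose that $P(1,1)$ is differentially algebraic in $q$. Then by \eqref{eq:P} the ratio $G_1/G_0$ is differentially algebraic as a function of $\sigma$. By Proposition~\ref{prop:asy}, $G_1/G_0\sim\hat y$ on the half-strip $|\Im\sigma-R_0|\le1$, $\Re\sigma>0$. By Cauchy's estimates this expansion may be differentiated termwise along $\Im\sigma=R_0$. So $\hat y$ satisfies the same equation, contrary to Theorem~\ref{thm:formal}.

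The last expression in Theorem~\ref{thm:DF} shows that $P(q^\nu,q^\nu)$ and $P(q^{\nu+1},q^{\nu+1})$ generate the same field over $\CC(q)$. This gives the statement for all integers $\nu\ge0$.
\end{proof}

\section{Partial theta series}\label{sec:theta}

In this section we prove Theorem~\ref{thm:main2} and Corollary~\ref{cor:main}. We first recall some facts about a function $C:\ZZ\to\CC$ of period $M$ and mean zero. The series $L(s,C)=\sum_{n\ge1}C(n)n^{-s}$ extends to an entire function. By the Mellin transform, as in \cite{LZ}, for every $d\ge1$,
\begin{equation}\label{eq:mellin}
\sum_{n\ge1}C(n)e^{-tn^d}\sim\sum_{k\ge0}L(-dk,C)\frac{(-t)^k}{k!}
\end{equation}
as $t\to0$ in the sector $|\arg t|\le\pi/4$. For $d=1$ this is a convergent Taylor expansion. Write $C(n)=\sum_{l\bmod M}c_l\,\ee(ln/M)$. The partial fraction expansion of $1/(e^t-1)$ then gives
\begin{equation}\label{eq:L}
L(-j,C)=j!\left(\frac{iM}{2\pi}\right)^{j+1}\sum_{l\ge1}\frac{c_l-(-1)^jc_{-l}}{l^{j+1}}\qquad(j\ge1).
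\end{equation}

\begin{lem}\label{lem:div}
Let $d\ge2$ and $C\ne0$. If $d$ is odd or $C$ is not even, then the series on the right of \eqref{eq:mellin} has radius of convergence zero.
\end{lem}

\begin{proof}
If $C$ is not even, then $c_l\ne c_{-l}$ for some $l\ge1$, and we consider even $k$. If $C$ is even, then $d$ is odd and $c_l+c_{-l}\ne0$ for some $l\ge1$, and we consider odd $k$. In both cases the sum in \eqref{eq:L} with $j=dk$ is dominated for large $k$ by its first nonzero term. So $|L(-dk,C)|\ge\gamma^k(dk)!$ for some $\gamma>0$ and infinitely many $k$.
\end{proof}

\begin{prop}\label{prop:padic}
Let $d$ and $\chi$ be as in Theorem~\ref{thm:main2}, and suppose that $\chi$ has mean zero. Then the formal series $\hat\theta(t)=\sum_{k\ge0}L(-dk,\chi)(-t)^k/k!$ is differentially transcendental.
\end{prop}

\begin{proof}
We may assume that $\chi$ takes integer values. Let $M$ be its period and let $p$ be a prime not dividing $M$. Fix embeddings of $\overline\QQ$ in $\CC$ and in $\CC_p$. Since $\chi$ has mean zero, the rational function
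\[
H(X)=\sum_{n\ge1}\chi(n)X^n
\]
is an integer polynomial divided by $1+X+\dots+X^{M-1}$. Hence it lies in $\ZZ_p[[X-1]]$. There is therefore a $\ZZ_p$-valued measure $\mu$ on $\ZZ_p$ such that $H(X)=\int X^x\,d\mu(x)$ for $|X-1|_p<1$; see \cite[\S12.2]{Washington}.

Let $\xi$ be a root of unity of $p$-power order. Then $H$ is regular at $\xi$, so $\chi(n)\xi^n$ has mean zero, and by \eqref{eq:mellin} with $d=1$,
\[
\int x^j\xi^x\,d\mu(x)=\left(X\frac d{dX}\right)^{j}H\,\Big|_{X=\xi}=L(-j,\chi(n)\xi^n).
\]
By linearity, $\xi^x$ may be replaced by any $\overline\QQ$-valued function whose period is a power of $p$. Now let
\[
\Theta(q)=\int q^{x^d}d\mu(x)=\sum_{k\ge0}(q-1)^k\int\binom{x^d}{k}d\mu(x)\in\ZZ_p[[q-1]].
\]
For a root of unity $\zeta$ of $p$-power order, put $C_\zeta(n)=\chi(n)\zeta^{n^d}$. This function has mean zero, and
\[
\left(q\frac d{dq}\right)^k\Theta\,\Big|_{q=\zeta}=\int x^{dk}\zeta^{x^d}d\mu(x)=L(-dk,C_\zeta).
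\]
Thus the Taylor series $\Theta_\zeta$ of $\Theta$ at $\zeta$ has algebraic coefficients. Under the formal substitution $q=\zeta e^{-t}$ it becomes the series \eqref{eq:mellin} for $C_\zeta$. In particular $\Theta(e^{-t})=\hat\theta(t)$, and $\Theta\in\QQ[[q-1]]$.

Suppose that $\hat\theta$ is differentially algebraic. Then so is $\Theta$. By Lemma~\ref{lem:normal} there are $S$ and $T$ with integer coefficients such that $S[\Theta]\Theta^{(r)}=T[\Theta]$ and $S[\Theta]\ne0$. By the Weierstrass preparation theorem, the nonzero series $S[\Theta]\in\ZZ_p[[q-1]]$ has only finitely many zeros in $|q-1|_p<1$. Choose $\zeta$ of $p$-power order that is not one of them.

Then $\Theta_\zeta$ is a formal solution of $y^{(r)}=T[y]/S[y]$, and $S$ does not vanish at its initial values. These statements involve only algebraic numbers, so they also hold over $\CC$. Such a formal solution is determined by its initial values, so $\Theta_\zeta$ converges near $\zeta$ in $\CC$ by Cauchy's theorem.

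On the other hand $C_\zeta\ne0$. If $d$ is even, then $\zeta^{n^d}$ is an even function of $n$, so $C_\zeta$ is not even. Hence $\Theta_\zeta$ diverges by Lemma~\ref{lem:div}, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main2}]
Suppose that $\theta(q)=\sum_{n\ge1}\chi(n)q^{n^d}$ is differentially algebraic. Then so is
\[
\theta(q)-2\theta(q^{2^d})=\sum_{n\ge1}\chi_2(n)q^{n^d},\qquad\chi_2(n)=\chi(n)-2\chi(n/2),
\]
where $\chi(n/2)=0$ for odd $n$. The function $\chi_2$ is periodic with mean zero. It is nonzero, as one sees at the least $n\ge1$ with $\chi(n)\ne0$. If $\chi$ is not even then neither is $\chi_2$, as one sees at the least $n\ge1$ with $\chi(n)\ne\chi(-n)$.

The expansion \eqref{eq:mellin} holds in a sector, so it may be differentiated termwise. Hence the formal series attached to $\chi_2$ is differentially algebraic, contrary to Proposition~\ref{prop:padic}.
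\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
The first statement is the case $\chi=1$ of Theorem~\ref{thm:main2}.

The area generating function for stacks is
\[
\frac1{(q;q)_\infty^2}\sum_{n\ge1}(-1)^{n-1}q^{n(n+1)/2};
\]
see \cite[\S2.5]{Stanley}. The product is differentially algebraic. The sum equals $1-q^{-1/8}\sum_{n\ge1}\chi(n)q^{n^2/8}$, where $\chi$ is the odd character modulo $4$. So Theorem~\ref{thm:main2} gives the second statement.

For the third, Watson's transformation formula \cite{Watson} shows that
\[
e^{t/24}f(e^{-t})-\sqrt{\frac{24t}\pi}\int_0^\infty e^{-3tx^2/2}\,\frac{\sinh tx}{\sinh(3tx/2)}\,dx
\]
is exponentially small as $t\to0$ in $|\arg t|\le\pi/4$. We have
\[
\frac{\sinh y}{\sinh(3y/2)}=\sum_{n\ge1}\chi(n)e^{-ny/2}\qquad(y>0),
\]
where $\chi$ is now the odd character modulo $6$. Expanding this function by \eqref{eq:mellin} with $d=1$ and integrating termwise gives $e^{t/24}f(e^{-t})\sim2\hat\theta(-t/24)$. Here $\hat\theta$ is the series of Proposition~\ref{prop:padic} for this $\chi$ and $d=2$. Since $\hat\theta$ is differentially transcendental, so is $f$.
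\end{proof}

\section{Open problems}\label{sec:open}

Skew shapes and stacks are subclasses of the convex polyominoes, but differential transcendence does not pass from a subclass to a larger class.

\begin{conj}
The area generating functions for directed convex polyominoes and for convex polyominoes are differentially transcendental.
\end{conj}

If $d$ and $\chi$ are both even, then $L(-dk,\chi)=0$ for $k\ge1$ by \eqref{eq:L}. The asymptotic series used in Section~\ref{sec:theta} then carries no information.

\begin{problem}
Decide whether $\sum q^{n^d}$ is differentially transcendental for even $d\ge4$.
\end{problem}

The proof of Theorem~\ref{thm:formal} needs only an exponentially small solution of the recurrence and one zero of $G_0$. Similar ingredients may be available for other $q$-hypergeometric series.

\begin{problem}
Determine the pairs $(x,y)\in\CC^2$ for which $P(x,y)$ is differentially algebraic in $q$. More generally, is a Nahm sum differentially algebraic only when it can be expressed through modular forms and elementary functions?
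\end{problem}

\begin{thebibliography}{99}

\bibitem{ADH} B. Adamczewski, T. Dreyfus and C. Hardouin, Hypertranscendence and linear difference equations, \emph{J. Amer. Math. Soc.} 34 (2021), 475--503.

\bibitem{AK} J. E. Andersen and R. Kashaev, A TQFT from quantum Teichm\"uller theory, \emph{Comm. Math. Phys.} 330 (2014), 887--934.

\bibitem{BMV} M. Bousquet-M\'elou and X. G. Viennot, Empilements de segments et $q$-\'enum\'eration de polyominos convexes dirig\'es, \emph{J. Combin. Theory Ser. A} 60 (1992), 196--224.

\bibitem{DF} M.-P. Delest and J.-M. F\'edou, Enumeration of skew Ferrers diagrams, \emph{Discrete Math.} 112 (1993), 65--79.

\bibitem{DVH} L. Di Vizio and C. Hardouin, Descent for differential Galois theory of difference equations: confluence and $q$-dependence, \emph{Pacific J. Math.} 256 (2012), 79--104.

\bibitem{Faddeev} L. D. Faddeev, Discrete Heisenberg--Weyl group and modular group, \emph{Lett. Math. Phys.} 34 (1995), 249--254.

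\bibitem{GGM} S. Garoufalidis, J. Gu and M. Mari\~no, The resurgent structure of quantum knot invariants, \emph{Comm. Math. Phys.} 386 (2021), 469--493.

\bibitem{GK} S. Garoufalidis and R. Kashaev, From state integrals to $q$-series, \emph{Math. Res. Lett.} 24 (2017), 781--801.

\bibitem{GZ} S. Garoufalidis and D. Zagier, Knots and their related $q$-series, \emph{SIGMA} 19 (2023), 082.

\bibitem{Habiro} K. Habiro, Cyclotomic completions of polynomial rings, \emph{Publ. Res. Inst. Math. Sci.} 40 (2004), 1127--1146.

\bibitem{KS} J. S. Kim and D. Stanton, Ratios of Hahn--Exton $q$-Bessel functions and $q$-Lommel polynomials, arXiv preprint, 2020.

\bibitem{KS2} J. S. Kim and D. Stanton, Three families of $q$-Lommel polynomials, \emph{S\'em. Lothar. Combin.} 87B (2023), Article 8.

\bibitem{KR} D. A. Klarner and R. L. Rivest, Asymptotic bounds for the number of convex $n$-ominoes, \emph{Discrete Math.} 8 (1974), 31--40.

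\bibitem{KoS} H. T. Koelink and R. F. Swarttouw, On the zeros of the Hahn--Exton $q$-Bessel function and associated $q$-Lommel polynomials, \emph{J. Math. Anal. Appl.} 186 (1994), 690--710.

\bibitem{LZ} R. Lawrence and D. Zagier, Modular forms and quantum invariants of 3-manifolds, \emph{Asian J. Math.} 3 (1999), 93--107.

\bibitem{LR} L. Lipshitz and L. A. Rubel, A gap theorem for power series solutions of algebraic differential equations, \emph{Amer. J. Math.} 108 (1986), 1193--1213.

\bibitem{Neishtadt} A. I. Neishtadt, The separation of motions in systems with rapidly rotating phase, \emph{J. Appl. Math. Mech.} 48 (1984), 133--139.

\bibitem{Pak} I. Pak, Complexity problems in enumerative combinatorics, in \emph{Proceedings of the International Congress of Mathematicians}, Rio de Janeiro, 2018.

\bibitem{Rubel} L. A. Rubel, A survey of transcendentally transcendental functions, \emph{Amer. Math. Monthly} 96 (1989), 777--788.

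\bibitem{Stanley} R. P. Stanley, \emph{Enumerative Combinatorics}, Vol.~1, 2nd ed., Cambridge University Press, 2012.

\bibitem{Titchmarsh} E. C. Titchmarsh, \emph{The Theory of Functions}, 2nd ed., Oxford University Press, 1939.

\bibitem{Washington} L. C. Washington, \emph{Introduction to Cyclotomic Fields}, 2nd ed., Springer, 1997.

\bibitem{Watson} G. N. Watson, The final problem: an account of the mock theta functions, \emph{J. London Math. Soc.} 11 (1936), 55--80.

\end{thebibliography}

\end{document}
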